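\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{\bf Hypercontractivity for Functional Stochastic Partial Differential Equations with Localized Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\def\R{\mathbb R}\def\H{\mathbb H}\def\U{\mathbb U}\def\E{\mathbb E}\def\P{\mathbb P}
\def\T{\mathbb T}\def\LL{\mathbb L}\def\C{\mathscr C}\def\X{\mathscr X}\def\F{\mathscr F}
\def\B{\mathscr B}\def\RR{\mathcal R}\def\d{{\rm d}}\def\e{{\rm e}}\def\vv{\varepsilon}
\def\si{\sigma}\def\<{\langle}\def\>{\rangle}\def\Ent{{\rm Ent}}\def\var{{\rm var}}
\maketitle

\begin{abstract}
We prove the dimension-free Harnack inequality for semilinear functional stochastic partial differential equations whose nonlinearity need not lie in the range of the noise. It is enough that the deterministic linearized equations are approximately controllable in short time, with a bound on the cost. As a consequence, dissipative reaction-diffusion equations with Lipschitz coefficients are hypercontractive, $L^2$-compact and exponentially convergent in entropy, variance and total variation when the noise and the memory act only in an arbitrarily small ball. In one dimension, a single Brownian motion at one end point suffices. A local form of the criterion shows that the Navier--Stokes equation on the two-dimensional torus, with any viscosity, any smooth body force and a white-in-time noise supported in an arbitrarily small disc, is strong Feller and exponentially mixing in total variation. The main tool is a Bismut type formula with a sub-Gaussian weight, built from infinitely many finite-dimensional anticipating controls.
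\end{abstract}

\section{Introduction}

A Markov semigroup $P_t$ with invariant probability measure $\mu$ is hypercontractive if its norm $\|P_t\|_{2\to4}$ from $L^2(\mu)$ to $L^4(\mu)$ equals $1$ for large $t$. This property goes back to Nelson \cite{N}, and for symmetric semigroups it is characterized by the log-Sobolev inequality of Gross \cite{G}. That inequality fails for the Dirichlet form of an equation with memory or with degenerate noise. For such equations Wang \cite{W17} and Bao, Wang and Yuan \cite{BWY1,BWY2} derived hypercontractivity from the dimension-free Harnack inequality of \cite{W97} together with a pathwise contraction. In finite dimensions the contraction has since been weakened to dissipativity at large distances \cite{MW,HKMR}.

In the infinite-dimensional results \cite{W17,BWY2}, the Harnack inequality is proved by an adapted coupling by change of measures \cite{W13}. The nonlinear part of the drift lies in the range of the noise and is cancelled by Girsanov's theorem. This excludes a reaction term which acts in the whole domain while the noise acts in a part of it, or on the boundary. For linear equations no such structure is needed: the strong Feller property and the Harnack inequality are both equivalent to null controllability \cite{DZ,RW}.

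For nonlinear equations much less is known. Malliavin calculus gives Harnack inequalities for some finite-dimensional degenerate diffusions \cite{WZ}, and the strong Feller property when only finitely many modes are unforced \cite{EH}. For more degenerate noise, Hairer and Mattingly \cite{HM} replaced the strong Feller property by an asymptotic version. For noise localized in physical space, the mixing theorems known to us, beginning with those of Shirikyan \cite{S15,S21} for bounded forces, hold in the dual-Lipschitz metric or in similar weak metrics. They give no information on densities, and hence none on entropy or total variation.

The purpose of this paper is to extend the linear principle, that controllability implies the Harnack inequality, to nonlinear equations. The controls are allowed to depend on the whole path of the solution, so deterministic Carleman estimates can be used as they stand.

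Let $\H,\U$ be separable Hilbert spaces, and let $A$ be a self-adjoint operator on $\H$ with $A\le-\lambda_1<0$. For $s\in\R$, let $\H_s$ be the Hilbert space with norm $|(-A)^s\cdot|$. Fix $r_0\ge0$ and equip $\C=C([-r_0,0];\H)$ with the uniform norm $\|\cdot\|_\infty$. The segment of a path $X$ at time $t$ is $X_t=X(t+\cdot)\in\C$. Given a cylindrical Wiener process $W$ on $\U$, consider the functional stochastic partial differential equation (FSPDE)
\begin{equation}\label{E}
\d X(t)=\{AX(t)+F(X(t))\}\d t+\si\{b(X_t)\d t+\d W(t)\},\qquad X_0=\xi\in\C.
\end{equation}
We use the following conditions.
\begin{enumerate}
\item[{\bf (A1)}] $\si$ is a Hilbert--Schmidt operator from $\U$ to $\H_{-\gamma}$ for some $\gamma\in[0,\frac12)$, and $b:\C\to\U$ is Lipschitz.
\item[{\bf (A2)}] For some $\alpha\in[\frac12,1)$, the map $F:\H\to\H_{-\alpha}$ is Fr\'echet differentiable, and $DF$ is bounded and Lipschitz in operator norm.
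\item[{\bf (A3)}] There are $K,m>0$ with the following property. For all $\tau,\vv\in(0,1]$, $x\in C([0,\tau];\H)$ and $y_0\in\H$, there is $h\in L^2([0,\tau];\U)$ such that the mild solution of
\begin{equation}\label{LIN}
y'(t)=Ay(t)+DF(x(t))y(t)+\si h(t),\qquad y(0)=y_0,
\end{equation}
satisfies $|y(\tau)|\le\vv|y_0|$, and $\|h\|_{L^2}\le\e^{K\tau^{-m}}\vv^{-K}|y_0|$.
\item[{\bf (A4)}] There are $c_0,\lambda_0>0$ such that the solution $x^\xi$ of \eqref{E} with $W=0$ satisfies $\|x^\xi_t\|_\infty\le c_0(1+\e^{-\lambda_0t}\|\xi\|_\infty)$ for all $t\ge0$ and $\xi\in\C$.
\end{enumerate}
Condition {\bf (A3)} is deterministic, and it requires no regularity of $h$ as a function of $x$. By {\bf (A1)}, the stochastic convolution $Z(t)=\int_0^t\e^{(t-s)A}\si\d W(s)$ has continuous paths in $\H$. Under {\bf (A2)}, a pathwise fixed point argument then gives a unique mild solution $X^\xi$. We write $\mu_t^\xi$ for the law of $X_t^\xi$, and $P_tf(\xi)=\mu_t^\xi(f)$ for $f$ in the set $\B_b(\C)$ of bounded measurable functions. The norm $\|\cdot\|_\var$ is dual to the uniform norm on $\B_b(\C)$.

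Our general criterion is the following.

\begin{thm}\label{T1} Assume {\bf (A1)}.
\begin{enumerate}
\item[$(1)$] If {\bf (A2)} and {\bf (A3)} hold, there is $c>0$ such that for all $t>0$, $p>1$, $\xi,\eta\in\C$ and $0\le f\in\B_b(\C)$,
\begin{equation}\label{HAR}
(P_{r_0+t}f(\xi))^p\le (P_{r_0+t}f^p(\eta))\exp\Big[\frac p{p-1}\,\e^{c(1\wedge t)^{-m}}\|\xi-\eta\|_\infty^2\Big].
\end{equation}
\item[$(2)$] If {\bf (A2)}--{\bf (A4)} hold, then $P_t$ has a unique invariant probability measure $\mu$, and $\mu(\e^{\vv\|\cdot\|_\infty^2})<\infty$ for some $\vv>0$. The semigroup is hypercontractive, and $P_t$ is compact in $L^2(\mu)$ for large $t$. Moreover, there are $c,\lambda>0$ such that for all $t\ge0$,
\begin{equation}\label{EXP}
\begin{split}
&\mu((P_tf)\log P_tf)\le c\,\e^{-\lambda t}\mu(f\log f),\qquad f\ge0,\ \mu(f)=1,\\
&\|P_t-\mu\|_{2\to2}\le c\,\e^{-\lambda t},\qquad
\|\mu_t^\xi-\mu\|_\var\le c\,\e^{-\lambda t}(1+\|\xi\|_\infty).
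\end{split}
\end{equation}
The entropy estimate also holds for the adjoint $P_t^*$ in $L^2(\mu)$.
\item[$(3)$] Suppose only that {\bf (A2)} holds on each ball of $\H$, that {\bf (A3)} holds for paths $x$ in each ball, with constants depending on the ball, and that solutions do not explode. Then $\xi\mapsto\mu_t^\xi$ is continuous in total variation for every $t>r_0$.
\end{enumerate}
\end{thm}

If $F=0$ and $\si$ has a bounded right inverse, {\bf (A3)} holds with $h(t)=-\tau^{-1}\si^{-1}\e^{tA}y_0$. So assertion (2) contains the hypercontractivity theorem of \cite{BWY2} for non-degenerate noise. We now apply the criterion to two classes of equations with localized noise. To our knowledge, even the strong Feller property is new for both.

\subsection{Reaction-Diffusion FSPDEs}

Let $D\subset\R^d$, $d\le3$, be a bounded connected smooth domain, and let $\H=L^2(D;\R^\ell)$. Let $g\in C^1(\R^\ell;\R^\ell)$ have a bounded and Lipschitz derivative. We consider two kinds of forcing.

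\smallskip\noindent{\bf (I) Noise in a ball.} Let $O$ be any open ball with $\overline O\subset D$. Let $\{\varphi_j\}_{j\ge1}$ be an orthonormal eigenbasis of the Dirichlet Laplacian of $O$, ordered by eigenvalue and extended by zero to $D$. Take a bounded sequence $\{q_j\}$ with $q_j\ge cj^{-k}$ for some $c,k>0$, and with $\sum_jq_j^2<\infty$ if $d\ge2$. On $\U=L^2(O)$ define $\si\varphi_j=(q_j\varphi_j,0,\dots,0)$, and consider
\begin{equation}\label{RD1}
\partial_tu=\Delta u+g(u)+\si\{b(u_t)+\dot W\},\qquad u|_{\partial D}=0.
\end{equation}
Only the first component is forced, and only in $O$. For $\ell\ge2$ we assume the cascade condition
$$\partial_jg_i=0\ \text{ for } j<i-1,\qquad \inf|\partial_{i-1}g_i|>0\ \text{ for } 2\le i\le\ell.$$

\noindent{\bf (II) One Brownian motion at the boundary.} Let $D=(0,1)$, $\ell=1$ and $\U=\R$, and consider
\begin{equation}\label{RD2}
\partial_tu=\partial_x^2u+g(u),\qquad -\partial_xu(t,0)=b(u_t)+\dot W(t),\qquad u(t,1)=0.
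\end{equation}
This is \eqref{E} with $\si=\delta_0$, where $A=\partial_x^2$ has the Neumann condition at $0$ and the Dirichlet condition at $1$.

\smallskip
In both cases $u_t$ denotes the segment, $b:\C\to\U$ is Lipschitz, and $\lambda_1$ is the first eigenvalue of $-A$.

\begin{thm}\label{T2} For each of the equations \eqref{RD1} and \eqref{RD2}, the following assertions hold.
\begin{enumerate}
\item[$(1)$] The Harnack inequality \eqref{HAR} holds with $m=1$.
\item[$(2)$] If $\limsup_{|s|\to\infty}\<g(s),s\>/|s|^2<\lambda_1$ and $|b(\xi)|=o(\|\xi\|_\infty)$ as $\|\xi\|_\infty\to\infty$, then all conclusions of Theorem $\ref{T1}(2)$ hold.
\end{enumerate}
\end{thm}

The order $\e^{c/t}$ in (1) is optimal in case (I). Indeed, for $\ell=1$, $g=0$ and $b=0$, the best constant is half the squared cost of null controls, and this cost is at least $\e^{c'/t}$ for small $t$ \cite{M04}.

\paragraph{Example 1.1.} In \eqref{RD2} take $g(s)=L_1\sin s$ and $b(\xi)=L_2\tanh\int_0^1\xi(-r_0,x)\d x$. Then $P_t$ is hypercontractive for all $L_1,L_2\in\R$ and $r_0\ge0$. For $L_1>\pi^2/4$ and $L_2=0$ the noise-free equation has several equilibria, so the pathwise contraction used in \cite{BWY2} fails.

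\paragraph{Example 1.2.} The memory in \eqref{RD1} acts only where the noise does, and this restriction cannot be dropped. Let $\ell=1$, $r_0>0$ and $0<a<\lambda_1$. Consider the stationary solution of the stable linear equation
$$\partial_tu=\Delta u+au(t-r_0)+\si\dot W,\qquad u|_{\partial D}=0.$$
Then $\|P_t-\mu\|_{2\to2}=1$ for every $t>0$.

\begin{proof} On $D\setminus\overline O$ we have $au(s-r_0)=(\partial_s-\Delta)u(s)$ in the sense of distributions. By iteration, $u_t$ determines the whole past of $u$ on this set. Hence, for nonzero $0\le\varphi\in C_0^\infty(D\setminus\overline O)$, the centered Gaussian variable $\<u(0),\varphi\>$ equals $f(u_t)$ for a measurable $f$. Its variance is at least $\int_0^{r_0}|\si^*\e^{s\Delta}\varphi|^2\d s>0$. Since it is also a function of $u_0$, we get $\|P_tf\|_2=\|f\|_2>0$ and $\mu(f)=0$.
\end{proof}

\subsection{Navier--Stokes Equations}

Let $\T^2=\R^2/\mathbb Z^2$. Let $\LL$ be the space of divergence-free fields with mean zero in $\U=L^2(\T^2;\R^2)$, and let $\Pi$ be the orthogonal projection onto $\LL$. Fix $k\ge3$ and any nonzero $0\le\chi\in C^\infty(\T^2)$. Put
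$$\Lambda v=\chi\Big(v-\frac{\int\chi v}{\int\chi}\Big),\qquad \si=\Pi\Lambda(1-\Delta)^{-k}.$$
For $\nu>0$ and a smooth $g\in\LL$, consider
\begin{equation}\label{NS}
\d u=\{\nu\Delta u-\Pi(u\cdot\nabla u)+g\}\d t+\si\d W,\qquad u(0)=u_0\in\LL.
\end{equation}
Up to a pressure gradient, the random force is supported in ${\rm supp}\,\chi$. The subtraction in $\Lambda$ keeps the total momentum equal to zero.

\begin{thm}\label{T3} For every choice of $\nu,g,\chi$ and $k$ as above, the laws $\mu_t^{u_0}$ of the solutions to \eqref{NS} have the following properties.
\begin{enumerate}
\item[$(1)$] For every $t>0$, the map $u_0\mapsto\mu_t^{u_0}$ is continuous on $\LL$ in total variation.
\item[$(2)$] There is a unique invariant probability measure $\mu$. It has full support in $\LL$, and it is equivalent to $\mu_t^{u_0}$ for all $t>0$ and $u_0\in\LL$.
\item[$(3)$] There are $c,\lambda>0$ such that $\|\mu_t^{u_0}-\mu\|_\var\le c\,\e^{-\lambda t}(1+\|u_0\|_{L^2}^2)$ for all $t\ge0$ and $u_0\in\LL$.
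\end{enumerate}
\end{thm}

Conclusions of this type were obtained in \cite{FM,GM} for noise which is non-degenerate on the whole phase space. We do not prove hypercontractivity for \eqref{NS}; our argument for it needs the global bounds in {\bf (A2)} and {\bf (A3)}.

\medskip
Section 2 establishes the derivative formula on which all three theorems rest. Sections 3, 4 and 5 contain the proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}.

\section{A derivative formula with sub-Gaussian weight}

We will cancel a perturbation of the initial datum by a perturbation of the noise. As in \cite{HM}, we use regularized least-squares controls on successive time intervals. In \cite{HM} the intervals have unit length, so the perturbation disappears only as $t\to\infty$. Here their lengths are summable, as in the method of Lebeau and Robbiano \cite{LR} and Miller \cite{M10} for deterministic linear equations. The decay gained on the earlier intervals pays for the dimension, the size and the Lipschitz constant of the control on the next one.

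In this section we assume {\bf (A1)} and {\bf (A2)}. We fix $R\in(0,\infty]$ and assume {\bf (A3)} only for paths with $\|x\|_\infty\le R$. Constants $C$ depend only on $r_0$ and on the data in these assumptions.

For $T\le r_0+1$ let $\X_T=C([0,T];\H)$, and write $(Sv)(t)=\int_0^t\e^{(t-s)A}v(s)\d s$. The norm of $\e^{tA}$ from $\H_{-s}$ to $\H$ is at most $Ct^{-s}$ for $s\in[0,1)$. In particular $\|S\si h\|_\infty\le C\|h\|_{L^2}$. For $x,z\in\X_T$, let $\RR_xz$ be the solution $y$ of $y=S(DF(x)y)+z$. The singular Gronwall inequality \cite[Lemma 7.1.1]{He} gives
\begin{equation}\label{GR}
\begin{split}
&|(\RR_xz)(t)|\le|z(t)|+C\int_0^t(t-s)^{-\alpha}|z(s)|\d s,\\
&\|\RR_xz-\RR_{x'}z\|_\infty\le C\|x-x'\|_\infty\|z\|_\infty.
\end{split}
\end{equation}
The solution of \eqref{LIN} is $\RR_x(\e^{\cdot A}y_0+S\si h)$. We write its value at time $\tau$ as $J_xy_0+\mathcal A_xh$. By \eqref{GR}, the operators $J_x$ and $\mathcal A_x$ are bounded and Lipschitz in $x$, uniformly in $\tau\le1$.

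We first replace the controls in {\bf (A3)} by finite-dimensional ones which depend regularly on the path.

\begin{lem}\label{L1} There is $c_1>0$ with the following property. For every $\tau\in(0,1]$ there are orthonormal $h_1,\dots,h_n\in L^2([0,\tau];\U)$ and linear operators $V_x:\H\to\R^n$, $x\in\X_\tau$, such that
$$n\le\e^{c_1\tau^{-m}},\qquad\|V_x\|\le\e^{c_1\tau^{-m}},\qquad\|V_x-V_{x'}\|\le\e^{c_1\tau^{-m}}\|x-x'\|_\infty,$$
and
$$\Big|J_xy+\sum_{i=1}^n(V_xy)_i\,\mathcal A_xh_i\Big|\le\e^{-\tau^{-m}}|y|,\qquad y\in\H,\ \|x\|_\infty\le R.$$
\end{lem}

\begin{proof} By {\bf (A1)}, the operator $h\mapsto(S\si h,(S\si h)(\tau))$ from $L^2([0,\tau];\U)$ to $L^2([0,\tau];\H)\times\H$ has Hilbert--Schmidt norm at most $C$. Let $h_1,\dots,h_n$ be its first $n$ right singular vectors, and let $\pi_n$ be the projection onto their span. For $\|h\|_{L^2}\le1$, the path $z=S\si(h-\pi_nh)$ satisfies
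$$\|z\|_{L^2}+|z(\tau)|\le Cn^{-1/2},\qquad \|z\|_\infty\le C.$$
Fix $q>1/(1-\alpha)$. Then $q>2$ and $\|z\|_{L^q}\le Cn^{-1/q}$. So \eqref{GR} and H\"older's inequality yield
$$\|\mathcal A_x-\mathcal A_x\pi_n\|\le Cn^{-1/q},\qquad x\in\X_\tau.$$
Put $\vv=\frac13\e^{-\tau^{-m}}$, $\Gamma=\e^{K\tau^{-m}}\vv^{-K}$ and $\beta=(\vv/\Gamma)^2$. Take the least $n$ with $Cn^{-1/q}\le\vv/\Gamma$. Define $B_x:\R^n\to\H$ by $B_xa=\sum_ia_i\mathcal A_xh_i$, and let
$$V_x=-(\beta+B_x^*B_x)^{-1}B_x^*J_x.$$
Since the $h_i$ are orthonormal, $B_x$ is bounded and Lipschitz in $x$ with constants independent of $n$. Hence $\|V_x\|\le C\beta^{-1}$, and the resolvent identity gives $\|V_x-V_{x'}\|\le C\beta^{-2}\|x-x'\|_\infty$. As $\beta^{-1}\le\e^{C\tau^{-m}}$, the first three bounds follow.

The vector $V_xy$ minimizes $|J_xy+B_xa|^2+\beta|a|^2$ over $a\in\R^n$. If $\|x\|_\infty\le R$, take $h$ from {\bf (A3)} with $y_0=y$, and let $a$ be the coordinate vector of $\pi_nh$. Then $|J_xy+B_xa|\le2\vv|y|$ and $\beta|a|^2\le\vv^2|y|^2$. So the minimum is at most $5\vv^2|y|^2$, which proves the last bound.
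\end{proof}

Next we integrate by parts in one deterministic direction, with an anticipating coefficient. For a random variable $M$, let $\|M\|_*=\sup_{p\ge2}p^{-1/2}\|M\|_{L^p(\P)}$. We regard $X=X^\xi$ as a random element of $\X_T$, and $\nabla_\zeta$ denotes the derivative in $\xi$ along $\zeta\in\C$.

\begin{lem}\label{L2} Let $\xi,\zeta\in\C$, $h\in L^2([0,T];\U)$ and $s\in[0,T)$. Suppose that $z=\e^{\cdot A}\zeta(0)+S\si h$ vanishes on $[0,s)$. Let $\psi:\X_T\to[-a,a]$ be measurable, with $|\psi(x)-\psi(x')|\le a\|x-x'\|_\infty$ whenever $x=x'$ on $[0,s)$. Then there is a random variable $M$ with $\|M\|_*\le Ca(\|\zeta\|_\infty+\|h\|_{L^2})$ such that
\begin{equation}\label{IBP}
\nabla_\zeta\E[(\psi G)(X^\xi)]=\E[\psi(X)\,DG(X)\RR_Xz]+\E[G(X)M]
\end{equation}
for every $G\in C_b^2(\X_T)$ for which the left side exists. If $\zeta=0$, the left side is zero.
\end{lem}

\begin{proof} Write $\delta=\|\zeta\|_\infty+\|h\|_{L^2}$. For $\vv>0$ define $X^\vv$ by $X^\vv_0=\xi+\vv\zeta$ and
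$$X^\vv-X=S\big(F(X^\vv)-F(X)\big)+\vv z\quad\text{on }[0,T].$$
This process is adapted and equals $X$ on $[0,s)$. By {\bf (A2)} and the singular Gronwall inequality,
\begin{equation}\label{DIF}
\|X^\vv-X\|_\infty\le C\vv\delta,\qquad\|X^\vv-X-\vv\RR_Xz\|_\infty\le C\vv^2\delta^2.
\end{equation}
It solves \eqref{E} with initial segment $\xi+\vv\zeta$ and noise $W+\vv\int_0^\cdot\phi^\vv(t)\d t$, where
$$\phi^\vv(t)=h(t)+\vv^{-1}\{b(X_t)-b(X^\vv_t)\},\qquad\|\phi^\vv\|_{L^2}\le C\delta.$$
Let $I^\vv=\int_0^T\<\phi^\vv,\d W\>$ and $L^\vv=\exp[-\vv I^\vv-\frac12\vv^2\|\phi^\vv\|_{L^2}^2]$. Girsanov's theorem gives $\E[(\psi G)(X^{\xi+\vv\zeta})]=\E[(\psi G)(X^\vv)L^\vv]$. Therefore
\begin{equation}\label{QUO}
\frac{\E(\psi G)(X^{\xi+\vv\zeta})-\E(\psi G)(X)}\vv=\E\Big[\psi(X)\frac{G(X^\vv)-G(X)}\vv\Big]+\E[G(X^\vv)M^\vv],
\end{equation}
where $M^\vv=\vv^{-1}\{\psi(X^\vv)L^\vv-\psi(X)\}$. We have
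$$|M^\vv|\le Ca\delta+a(|I^\vv|+C\vv\delta^2)(1\vee L^\vv).$$
The deterministic bound on $\|\phi^\vv\|_{L^2}$ implies $\|I^\vv\|_*\le C\delta$, and $L^\vv\to1$ in every $L^p(\P)$. Hence $\limsup_{\vv\to0}\|M^\vv\|_{L^p}\le Ca\delta\sqrt p$ for every $p\ge2$.

Let $M$ be a weak limit in $L^2(\P)$ of $M^\vv$ along a sequence $\vv\to0$. It does not depend on $G$, and $\|M\|_*\le Ca\delta$ by weak lower semicontinuity. By \eqref{DIF}, the identity \eqref{QUO} converges to \eqref{IBP} along this sequence.
\end{proof}

Let $\F$ be the algebra of functions $f(\xi)=\varphi(\<\xi(\theta_1),e_1\>,\dots,\<\xi(\theta_n),e_n\>)$ with $n\ge1$, $\varphi\in C_b^2(\R^n)$, $\theta_i\in[-r_0,0]$ and $e_i\in\H$. It generates the Borel $\si$-field of $\C$. On $\X_T$ put $\Theta(x)=1\wedge(R-\|x\|_\infty)^+$, so that $\Theta\equiv1$ if $R=\infty$.

\begin{thm}\label{T4} Let $t\in(0,1]$, $T=r_0+t$ and $\xi,\zeta\in\C$. There is a random variable $M$ with $\|M\|_*\le\e^{Ct^{-m}}\|\zeta\|_\infty$ such that
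$$\nabla_\zeta\E[\Theta(X^\xi)f(X^\xi_T)]=\E[f(X^\xi_T)M]$$
for every $f\in\F$ for which the left side exists.
\end{thm}

\begin{proof} Define $q\in(0,1)$ by $q^{-m}=1+(2c_1+1)^{-1}$. Put $t_k=t(1-q^k)$, $\tau_k=t_{k+1}-t_k$ and $a_k=\tau_k^{-m}$ for $k\ge0$. Then $a_k=a_0q^{-mk}$, so that
\begin{equation}\label{SUM}
s_k:=\sum_{j<k}a_j=(2c_1+1)(a_k-a_0).
\end{equation}
Apply Lemma \ref{L1} on each interval $[t_k,t_{k+1}]$. This gives functions $h_{k,i}$, $1\le i\le n_k$, which we extend by zero to $[0,T]$. It also gives operators $V^k_x$, which depend only on the restriction of $x\in\X_T$ to $[t_k,t_{k+1}]$. Define recursively
$$y^0_x=\RR_x(\e^{\cdot A}\zeta(0)),\qquad \rho_k(x)=y^k_x(t_k),\qquad
y^{k+1}_x=y^k_x+\sum_{i=1}^{n_k}(V^k_x\rho_k(x))_i\,\RR_xS\si h_{k,i}.$$
Thus $y^k_x$ solves \eqref{LIN} with a control which vanishes after $t_k$, and $\rho_k(x)$ depends only on the restriction of $x$ to $[0,t_k)$. If $\Theta(x)>0$, Lemma \ref{L1} gives $|\rho_{k+1}(x)|\le\e^{-a_k}|\rho_k(x)|$. For such $x$ we obtain
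\begin{equation}\label{RHO}
|\rho_k(x)|\le\e^{-s_k}\|\zeta\|_\infty,\qquad\sup_{r\in[t,T]}|y^k_x(r)|\le C\e^{-s_k}\|\zeta\|_\infty.
\end{equation}

Let $\psi_{k,i}(x)=\Theta(x)(V^k_x\rho_k(x))_i$. Suppose that $x=x'$ on $[0,t_k)$. Then $\rho_k(x)=\rho_k(x')$, and this vector satisfies \eqref{RHO} unless $\Theta(x)=\Theta(x')=0$. Since $\Theta$ is $1$-Lipschitz, $\psi_{k,i}$ satisfies the hypothesis of Lemma \ref{L2} with $s=t_k$ and $a=2\e^{c_1a_k-s_k}\|\zeta\|_\infty$.

Put $G(x)=f(x_T)$. Apply Lemma \ref{L2} with $(\psi,\zeta,h)$ equal to $(\Theta,\zeta,0)$, and then equal to each $(\psi_{k,i},0,h_{k,i})$. Denote the resulting random variables by $M_0$ and $M_{k,i}$. Adding the identities with $k<j$, we get
$$\nabla_\zeta\E[(\Theta G)(X^\xi)]=\E[\Theta(X)DG(X)y^j_X]+\E\Big[G(X)\Big(M_0+\sum_{k<j}\sum_{i}M_{k,i}\Big)\Big].$$
The function $G$ depends only on the path on $[t,T]$. So, by \eqref{RHO}, the first term on the right tends to zero as $j\to\infty$. By \eqref{SUM} and $n_k\le\e^{c_1a_k}$,
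$$\sum_{k,i}\|M_{k,i}\|_*\le C\|\zeta\|_\infty\sum_k\e^{2c_1a_k-s_k}=C\|\zeta\|_\infty\,\e^{(2c_1+1)a_0}\sum_k\e^{-a_k}.$$
Here $a_0=((1-q)t)^{-m}$ and $a_k\ge q^{-mk}$. Hence $M=M_0+\sum_{k,i}M_{k,i}$ has the required properties.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We first pass from the derivative formula to the Harnack inequality by the entropy argument of \cite{ATW}.

\begin{proof}[Proof of Theorem $\ref{T1}(1)$] By the semigroup property and Jensen's inequality, we may assume $t\le1$. Put $P=P_{r_0+t}$, $\zeta=\eta-\xi$ and $\xi^s=\xi+s\zeta$. Since $\F$ is dense in $L^p$ of every finite measure on $\C$, it suffices to treat $f\in\F$ with $\inf f>0$.

Apply Theorem \ref{T4} at $\xi^s$ with $R=\infty$. The constant function $1$ shows that $\E M=0$. A centered variable satisfies $\E\e^{rM}\le\e^{Cr^2\|M\|_*^2}$ for all $r\in\R$, with a universal $C$. Thus
$$\E\e^{rM}\le\e^{\Sigma r^2},\qquad \Sigma:=\e^{ct^{-m}}\|\zeta\|_\infty^2,$$
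for a suitable $c$. Write $\Ent_s(v)=P(v\log v)(\xi^s)-Pv(\xi^s)\log Pv(\xi^s)$. For $v\in\F$ with $\inf v>0$, and for $\theta>0$, the entropy inequality gives
\begin{equation}\label{YO}
-\nabla_\zeta Pv(\xi^s)\le\theta\,\Ent_s(v)+\theta Pv(\xi^s)\log\E\e^{-M/\theta}\le\theta\,\Ent_s(v)+\frac\Sigma\theta Pv(\xi^s)
\end{equation}
whenever the derivative exists.

Let $\beta=\beta(s)=1+s(p-1)$ and $\Phi(s)=\beta^{-1}\log Pf^{\beta}(\xi^s)$. The function $(r,s)\mapsto Pf^r(\xi^s)$ is Lipschitz on $[1,p]\times[0,1]$, and its derivative in $r$ is jointly continuous. Hence $\Phi$ is Lipschitz, and $\nabla_\zeta Pf^\beta(\xi^s)$ exists wherever $\Phi'(s)$ does. At such points, \eqref{YO} with $v=f^\beta$ and $\theta=(p-1)/\beta$ gives
$$\Phi'(s)=\frac{(p-1)\Ent_s(f^\beta)+\beta\,\nabla_\zeta Pf^\beta(\xi^s)}{\beta^2Pf^\beta(\xi^s)}\ge-\frac\Sigma{p-1}.$$
Integration over $[0,1]$ proves \eqref{HAR}.
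\end{proof}

For assertion (2) we use Harris' theorem in the following form \cite[Theorem 1.5]{HMS}.

\begin{lem}\label{HARRIS} Let $P_t$ be a Markov semigroup on a Polish space, with transition probabilities $\mu_t^\xi$. Let $V\ge0$ be continuous and satisfy $P_tV\le C(1+\e^{-ct}V)$ for some $c,C>0$ and all $t\ge0$. Suppose that for every $r>0$ there are $t,\delta>0$ such that $\|\mu_t^\xi-\mu_t^\eta\|_\var\le2-\delta$ for $\xi,\eta\in\{V\le r\}$. Then there is a unique invariant probability measure $\mu$, and $\|\mu_t^\xi-\mu\|_\var\le C'\e^{-\lambda t}(1+V(\xi))$ for some $C',\lambda>0$.
\end{lem}

The remaining steps, from a Harnack inequality to hyperboundedness and then to hypercontractivity, follow the pattern of \cite{BWY1,W17,MW,HKMR}.

\begin{proof}[Proof of Theorem $\ref{T1}(2)$] (a) Choose $t_0>r_0$ with $c_0\e^{-\lambda_0t_0}\le\frac12$, and put $P=P_{t_0}$. By Gronwall's inequality, $\|X_t^\xi-x_t^\xi\|_\infty\le C\sup_{[0,t_0]}|Z|$ for $t\le t_0$. So {\bf (A4)} gives
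\begin{equation}\label{LY}
\|X^\xi_{t_0}\|_\infty\le\tfrac12\|\xi\|_\infty+\Xi,\qquad\Xi=C\Big(1+\sup_{[0,t_0]}|Z|\Big),
\end{equation}
and $V=\|\cdot\|_\infty$ satisfies the first hypothesis of Lemma \ref{HARRIS}. On a ball of $\C$, inequality \eqref{HAR} gives $\mu_{t_0}^\eta(B)\ge c\,\mu_{t_0}^\xi(B)^2$ for all Borel sets $B$, with $c>0$. This implies the second hypothesis. We obtain $\mu$ and the total variation estimate in \eqref{EXP}.

Let $V_a=\e^{a\|\cdot\|_\infty^2}$. By Fernique's theorem, $\E\e^{2\vv\Xi^2}<\infty$ for some $\vv>0$. Then \eqref{LY} implies
\begin{equation}\label{LY2}
PV_a\le CV_{a/2},\qquad 0<a\le\vv.
\end{equation}
In particular $PV_\vv\le\frac12V_\vv+C$. Hence $\sup_nP^nV_\vv(0)<\infty$, and so $\mu(V_\vv)<\infty$.

(b) Let $p\ge2$. Apply \eqref{HAR} with power $2$ to $|f|^{p/2}$, and integrate in $\eta$ over a ball of $\mu$-measure at least $\frac12$. This yields
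\begin{equation}\label{PT}
|Pf|^p\le(P|f|^{p/2})^2\le C\mu(|f|^p)V_{c_2},
\end{equation}
with $c_2$ independent of $p$. Fix $p\ge4\vee(c_2/\vv)$ and $n$ with $2^n\ge2p$. By \eqref{PT} and \eqref{LY2}, $|P^{n+1}f|\le C\|f\|_pV_{2^{-n}\vv}$. Therefore $\|P^{n+1}\|_{p\to2p}<\infty$.

Interpolation with the contraction on $L^1(\mu)$ shows that, for $1<r\le p$, the operator $P^{n+1}$ is bounded from $L^r(\mu)$ to $L^{r'}(\mu)$, where
$$1-\frac1{r'}=\frac{2p-1}{2p-2}\Big(1-\frac1r\Big).$$
Finitely many iterations give $\sup_{t\ge t_1}\|P_t\|_{3/2\to4}<\infty$ for some $t_1$. On the other hand, (a) implies $\|P_t-\mu\|_{\infty\to4}\to0$. Interpolating these two estimates, we get $\|P_t-\mu\|_{2\to4}\le\frac12$ for all large $t$. The semigroup property then gives the variance estimate in \eqref{EXP}.

(c) Fix such a $t$, with $t\ge t_0$. For $f\in L^2(\mu)$ put $a=\mu(f)$, $v=\|f-a\|_2$ and $w=P_tf-a$. Then $\mu(w)=0$ and $\|w\|_4\le v/2$. Since $4aw^3\le2a^2w^2+2w^4$,
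$$\mu((P_tf)^4)\le a^4+8a^2\mu(w^2)+3\mu(w^4)\le(a^2+v^2)^2.$$
Thus $\|P_t\|_{2\to4}=1$.

If $f_n\to0$ weakly in $L^2(\mu)$, then $P_tf_n\to0$ pointwise, because $f\mapsto P_tf(\xi)$ is a bounded functional on $L^2(\mu)$ by \eqref{PT}. The sequence $P_tf_n$ is bounded in $L^4(\mu)$, so it converges in $L^2(\mu)$. Hence $P_t$ is compact.

Finally, the Riesz--Thorin theorem gives $\|P_tf\|_{4/(4-3\theta)}\le\|f\|_{2/(2-\theta)}$ for $\theta\in[0,1]$. For bounded $f\ge0$ with $\mu(f)=1$, differentiation at $\theta=0$ yields
$$\mu((P_tf)\log P_tf)\le\tfrac23\mu(f\log f).$$
This extends to unbounded $f$ by truncation. The same argument applies to $\|P_t^*\|_{4/3\to2}=1$ and gives the factor $\frac12$ for $P_t^*$. Both semigroups decrease the entropy, so iteration proves the entropy estimates.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T1}(3)$] It suffices to consider a time $T\in(r_0,r_0+1]$. For $R<\infty$, replace $F(x)$ by $\kappa(|x|^2-R^2)F(x)$, where $\kappa$ is smooth, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. The new equation satisfies the assumptions of Section 2. The measure $\mu^{\xi,R}(f)=\E[\Theta(X^\xi)f(X_T^\xi)]$ is the same for both equations.

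For $f\in\F$, the function $\xi\mapsto\mu^{\xi,R}(f)$ is Lipschitz. Integrating Theorem \ref{T4} along the segment from $\xi$ to $\eta$ gives $\|\mu^{\xi,R}-\mu^{\eta,R}\|_\var\le C_R\|\xi-\eta\|_\infty$. Since $\mu_T^\eta-\mu^{\eta,R}$ is a positive measure of mass $1-\mu^{\eta,R}(1)$, it follows that
$$\|\mu_T^\xi-\mu_T^\eta\|_\var\le2C_R\|\xi-\eta\|_\infty+2\{1-\mu^{\xi,R}(1)\}.$$
Let $\eta\to\xi$ and then $R\to\infty$. The last term tends to zero because $X^\xi$ does not explode.
\end{proof}

\section{Proof of Theorem \ref{T2}}

We check the hypotheses of Theorem \ref{T1}. The control input is the following known consequence of the Carleman estimates of Fursikov and Imanuvilov \cite{FI}. See \cite{FZ} for $\ell=1$ and \cite{GT} for cascade systems.

\begin{lem}\label{NULL} Let $D$ be a bounded connected smooth domain, $O\subset D$ a nonempty open set, and $L\ge1$. There is $C>0$ with the following property. Let $\tau\in(0,1]$, and let $a=(a_{ij})$ be a measurable $\ell\times\ell$ matrix field on $(0,\tau)\times D$ with $|a|\le L$ and $a_{ij}=0$ for $j<i-1$. Suppose that each $a_{i,i-1}$, $i\ge2$, has a constant sign and modulus at least $1/L$. Then for every $y_0\in L^2(D;\R^\ell)$ there is $v\in L^2((0,\tau)\times O)$ with $\|v\|_{L^2}\le\e^{C/\tau}|y_0|$ such that the solution of
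$$\partial_ty=\Delta y+ay+(1_Ov,0,\dots,0),\qquad y|_{\partial D}=0,\qquad y(0)=y_0,$$
satisfies $y(\tau)=0$.
\end{lem}

\begin{proof}[Proof of Theorem $\ref{T2}$] (a) Condition {\bf (A1)} holds with $\gamma=0$ if $d\ge2$, and with any $\gamma\in(\frac14,\frac12)$ if $d=1$. For $F(u)=g\circ u$ we have
$$\|g(u+y)-g(u)-g'(u)y\|_{L^1}\le C|y|^2,\qquad\|(g'(u)-g'(\tilde u))y\|_{L^1}\le C|u-\tilde u|\,|y|.$$
Since $d\le3$, the space $L^1$ embeds in $\H_{-\alpha}$ for $\alpha>\frac34$. This proves {\bf (A2)}. Equation \eqref{LIN} has the bounded potential $a=g'(x(t))$, which satisfies the hypothesis of Lemma \ref{NULL} uniformly in the path $x$.

(b) We verify {\bf (A3)} in case (I). Take $v$ from Lemma \ref{NULL}, and put $h=\sum_{j\le n}q_j^{-1}\<v,\varphi_j\>\varphi_j$. Then $\|h\|_{L^2}\le Cn^k\|v\|_{L^2}$. The first component of $\si h$ is $\pi_nv$, where $\pi_n$ is now the projection onto the span of $\varphi_1,\dots,\varphi_n$.

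The domain of $(-\Delta_O)^{1/8}$ is $H^{1/4}(O)$, with no boundary condition. By Weyl's law, every $w\in H^{1/4}(D)$ therefore satisfies
$$\|(1-\pi_n)(w|_O)\|_{L^2(O)}\le Cn^{-1/(4d)}\|w\|_{H^{1/4}(D)}.$$
By duality, $1_O(v-\pi_nv)$ has norm at most $Cn^{-1/(4d)}\|v\|_{L^2}$ in $L^2([0,\tau];\H_{-1/8})$. Hence, by \eqref{GR}, the control $h$ achieves
$$|y(\tau)|\le Cn^{-1/(4d)}\e^{C/\tau}|y_0|.$$
Taking the least $n$ for which the coefficient of $|y_0|$ is at most $\vv$, we obtain {\bf (A3)} with $m=1$.

(c) In case (II), extend $a$ and $y_0$ evenly to $(-1,1)$. Apply Lemma \ref{NULL} on this interval with $O=(-\frac34,-\frac14)$. The controlled solution is $\bar y+w$, where $\bar y$ is the uncontrolled solution and $w(0)=0$. The function $\bar y$ is even, so its restriction to $(0,1)$ solves \eqref{LIN} with zero control. By parabolic regularity, $\|w\|_{L^2([0,\tau];H^2)}\le C\|v\|_{L^2}$. Thus $h(t)=-\partial_xw(t,0)$ satisfies $\|h\|_{L^2}\le\e^{C/\tau}|y_0|$. The restriction of $\bar y+w$ to $(0,1)$ solves \eqref{LIN} with this $h$ and vanishes at time $\tau$. So {\bf (A3)} holds with $m=1$, and assertion (1) follows in both cases.

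(d) Assume the hypotheses of (2). Then $\<g(s),s\>\le\kappa|s|^2+C$ for some $0\le\kappa<\lambda_1$. Since $\si$ is bounded from $\U$ to $\H_{-1/2}$, the energy estimate for the noise-free solution gives $c>0$ such that
$$\frac{\d}{\d t}|u(t)|^2\le-2c|u(t)|^2+C(1+|b(u_t)|^2)\le-2c|u(t)|^2+c\|u_t\|_\infty^2+C'.$$
Choose $\lambda>0$ with $\lambda+c\e^{\lambda r_0}<2c$. The function $\|\xi\|_\infty^2\e^{-\lambda t}+C'/c+1$ is a strict supersolution of this inequality, and it exceeds $|u|^2$ on $[-r_0,0]$. So it bounds $|u(t)|^2$ for all $t\ge0$. This proves {\bf (A4)}.
\end{proof}

\section{Proof of Theorem \ref{T3}}

Let $H^r$ denote the Sobolev space of divergence-free fields with mean zero. We write $\|\cdot\|_r$ for Sobolev norms and $\<\cdot,\cdot\>$ for the $L^2$ pairing. The operator $\si$ is Hilbert--Schmidt from $\U$ to $H^4$, so $Z$ is continuous in $H^4$. We use the following standard facts, which come from the energy estimates for $u-Z$; see \cite[Chapter 2]{KS}.
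\begin{enumerate}
\item[(i)] For $t>0$, $u(t)$ is a continuous function of $(u_0,Z)\in\LL\times C([0,t];H^4)$ with values in $\LL$, and this function maps bounded sets to bounded subsets of $H^4$. By interpolation, it is continuous with values in $H^3$.
\item[(ii)] If $u_0\in H^3$, then $u\in C([0,\infty);H^3)$.
\item[(iii)] $\E\|u(t)\|_0^2\le\e^{-ct}\|u_0\|_0^2+C$ for some $c,C>0$.
\end{enumerate}

We apply Theorem \ref{T1}(3) with $r_0=0$, $b=0$, $\H=H^3$, $A=\nu\Delta$ and $F(u)=g-\Pi(u\cdot\nabla u)$. The nonlinearity is a bounded bilinear map from $H^3\times H^3$ to $H^2$. So {\bf (A2)} holds on balls with $\alpha=\frac12$.

Fix an open disc $O$ with $\overline O\subset\{\chi>0\}$. To check {\bf (A3)} we use the classical parabolic and elliptic Carleman estimates \cite{FI,LL}. They are usually stated on a domain; on the torus there are no boundary terms, and they follow by patching the interior estimates. They provide a smooth function $\psi<0$ on $\T^2$ and constants $s_0,C\ge1$ such that, for $T\le1$, $s\ge s_0$ and $\theta=\theta(t)=sT/(t(T-t))$,
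\begin{align}
\int_0^T\!\!\int\e^{2\theta\psi}\theta|\nabla w|^2&\le C\int_0^T\!\!\int\e^{2\theta\psi}\big(|\partial_tw+\nu\Delta w|^2+1_O\theta^3|w|^2\big),\label{C1}\\
\int\e^{2\theta\psi}\theta|\nabla w|^2&\le C\int\e^{2\theta\psi}\big(|\Delta w|^2+1_O\theta^3|w|^2\big).\label{C2}
\end{align}
In \eqref{C1}, $w$ is any function with $w,\nabla^2w,\partial_tw\in L^2((0,T)\times\T^2)$. In \eqref{C2}, $t\in(0,T)$ is fixed and $w,\nabla^2w\in L^2(\T^2)$. Applying the first to the vorticity and the second to the velocity is a known device in the control of fluids, which goes back to \cite{FI}.

\begin{lem}\label{L5} For every $R<\infty$, condition {\bf (A3)} holds with $m=1$ for all paths $u\in C([0,\tau];H^3)$ with $\sup_t\|u(t)\|_3\le R$.
\end{lem}

\begin{proof} Constants in this proof may depend on $R$. We have $DF(u)y=-\Pi\,{\rm div}(u\otimes y+y\otimes u)$. This operator is bounded from $H^r$ to $H^{r-1}$ for $|r|\le3$. By the singular Gronwall inequality, the evolution operators $J_{t,t'}$ of $A+DF(u)$ are bounded on these spaces. For $-3\le r\le2$, they map $H^r$ to $H^{r+1}$ with norm at most $C(t'-t)^{-1/2}$.

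Let $\phi(\tau)\in H^{-3}$, $\phi(t)=J_{t,\tau}^*\phi(\tau)$ and $T=\tau/2$. By duality,
\begin{equation}\label{SM}
\|\phi(t)\|_3\le C\tau^{-3}\|\phi(\tau)\|_{-3},\qquad\|\phi(0)\|_0\le C\|\phi(t)\|_0,\qquad t\in[0,T].
\end{equation}
The field $\phi$ solves
$$-\partial_t\phi=\nu\Delta\phi+\Pi\Big(u\cdot\nabla\phi-\sum_l\phi_l\nabla u_l\Big).$$
Since $u$ is bounded in $W^{1,\infty}$, the function $\omega={\rm curl}\,\phi$ satisfies
$$|\partial_t\omega+\nu\Delta\omega|\le C(|\nabla\omega|+|\nabla\phi|),\qquad|\Delta\phi|=|\nabla\omega|.$$
Apply \eqref{C1} to $\omega$. Apply \eqref{C2} to the components of $\phi-\phi_O$, where $\phi_O(t)$ is the average of $\phi(t)$ over $O$, and integrate in time. Adding the results gives
$$\int_0^T\!\!\int\e^{2\theta\psi}(\theta-C)\big(|\nabla\omega|^2+|\nabla\phi|^2\big)\le C\int_0^T\!\!\int_O\e^{2\theta\psi}\theta^3\big(|\omega|^2+|\phi-\phi_O|^2\big).$$
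As $\theta\ge4s$, we can fix $s$, independently of $T$, so that $\theta-C\ge1$. The weight $\e^{2\theta\psi}\theta^3$ is bounded, and $\e^{2\theta\psi}\ge\e^{-C/T}$ for $t\in[T/4,3T/4]$. So \eqref{SM} and Poincar\'e's inequality on $\T^2$ and on $O$ yield
\begin{equation}\label{OB}
\|\phi(0)\|_0^2\le\e^{C/\tau}\int_0^T\|\nabla\phi(t)\|_{L^2(O)}^2\d t.
\end{equation}

The operator $\Lambda$ is symmetric in $L^2$, so $\si^*\phi=(1-\Delta)^{-k}\Lambda\phi$. Put $\vartheta=2/(2k+3)$. Since $\chi$ is bounded below on $O$, interpolation between the Sobolev norms of orders $-2k$ and $3$ gives
$$\|\nabla\phi\|_{L^2(O)}\le C\|\Lambda\phi\|_1\le C\|\si^*\phi\|_0^\vartheta\|\phi\|_3^{1-\vartheta}.$$
Insert this into \eqref{OB}, and use \eqref{SM} and the inequalities of H\"older and Young. For a suitable $K$ we obtain
$$\|\phi(0)\|_{-3}\le\vv\|\phi(\tau)\|_{-3}+\Gamma\|\si^*\phi\|_{L^2([0,\tau];\U)},\qquad\Gamma=\e^{K/\tau}\vv^{-K}.$$
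As a function of $\phi(\tau)$, the right side is the support function of the weakly compact convex set
$$\Big\{z-\int_0^\tau J_{t,\tau}\si h(t)\d t:\ \|z\|_3\le\vv,\ \|h\|_{L^2}\le\Gamma\Big\}\subset H^3.$$
By the Hahn--Banach theorem, this set contains $J_{0,\tau}y_0$ whenever $\|y_0\|_3\le1$. This is {\bf (A3)}.
\end{proof}

It remains to prove irreducibility. This follows from Coron's return method \cite{Co,CF}. We give the argument because our controls must have mean zero.

\begin{lem}\label{L6} For all $t>0$ and $u_0\in\LL$, the measure $\mu_t^{u_0}$ has full support in $\LL$.
\end{lem}

\begin{proof} Call a smooth time-dependent field \emph{admissible} if it has mean zero and equals $\nabla p+v$, where $p$ and $v$ are smooth and $v$ has compact support in $O$. Its projection by $\Pi$ is then $\si h$, with $h=(1-\Delta)^k(v/\chi)$. Every path $S\si h$ lies in the support of the Gaussian law of $Z$. So, by (i), it suffices to steer $u_0$ arbitrarily close to any smooth $u_1\in\LL$ at time $t$ by an admissible force.

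(a) Let $\wp$ be the Weierstrass function of $\T^2$ with its pole at the center of $O$. Let $\chi_0$ be smooth, equal to $1$ near the center, and supported in a smaller concentric disc. Consider the fields
$$\nabla^\perp\{(1-\chi_0)\,{\rm Im}(a\wp+a'\wp')\},\qquad a,a'\in\mathbb C.$$
They are divergence-free, and they are admissible by the Cauchy--Riemann equations. Since $\wp'$ and $\wp''$ have no common zero, they span $\R^2$ at every point outside ${\rm supp}\,\chi_0$. So, with smooth time-dependent coefficients, we can carry any given point, together with a neighborhood, into $O$. We then run the motion backwards.

Concatenating finitely many such motions gives an admissible divergence-free field $\bar u$ on $[0,1]\times\T^2$, vanishing near times $0$ and $1$, whose flow $\Psi_s$ has two properties. First, $\Psi_1={\rm id}$. Second, there are a smooth partition of unity $\{\psi_l\}$ and nondegenerate closed intervals $I_l\subset(0,1)$ with $\Psi_s({\rm supp}\,\psi_l)\subset O$ for $s\in I_l$.

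(b) Let $\tilde u_0$ be the value at time $t$ of the noise-free solution starting from $u_0$; it is smooth. Put
$$\mathcal DY=\partial_sY+\bar u\cdot\nabla Y+\sum_jY_j\nabla\bar u_j.$$
The equation $\mathcal DY=0$ transports $1$-forms along $\Psi_s$. Hence its solutions satisfy $Y(1)=Y(0)$, and $\mathcal D$ maps gradients to gradients. Let $Y^0,Y^1$ be the solutions starting from $\tilde u_0,u_1$.

Choose smooth $\beta_l$ increasing from $0$ to $1$, with $\beta_l'$ supported in $I_l$. Choose $\chi_1\in C_0^\infty(O)$ with integral $1$. Put
$$\beta=\sum_l\beta_l(s)\,\psi_l\circ\Psi_s^{-1},\qquad Y=(1-\beta)Y^0+\beta Y^1,\qquad y=\Pi\Big(Y-\chi_1\int Y\Big).$$
Then $y(0)=\tilde u_0$ and $y(1)=u_1$. The function $(\partial_s+\bar u\cdot\nabla)\beta$ has compact support in $O$. So $\mathcal Dy$ is the sum of a gradient and a field with compact support in $O$. Moreover, $y\cdot\nabla\bar u=\sum_jy_j\nabla\bar u_j$ wherever $\bar u$ is a gradient. It follows that the field $\partial_sy+\bar u\cdot\nabla y+y\cdot\nabla\bar u$, which has mean zero, is admissible. So are $\partial_s\bar u+\bar u\cdot\nabla\bar u$ and $\Delta\bar u$.

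(c) On $[0,\vv]$ let $u^\vv(r)=\vv^{-1}\bar u(r/\vv)+y(r/\vv)$. By (b), $u^\vv$ solves the Navier--Stokes equation with force $g$ plus an admissible force, up to the error $y\cdot\nabla y-\nu\Delta y-g$. Both this error and $\int_0^\vv\|\nabla u^\vv\|_{L^\infty}\d r$ are bounded uniformly in $\vv\le1$.

Let $u$ start from $u_0$, with no control until time $t-\vv$ and with the above admissible force afterwards. The $L^2$ energy estimate for $u(t-\vv+\cdot)-u^\vv$ gives
$$\|u(t)-u_1\|_0\le C\big(\|u(t-\vv)-\tilde u_0\|_0+\vv\big),$$
which tends to zero with $\vv$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T3}$] By (ii), Lemma \ref{L5} and Theorem \ref{T1}(3), the map $v\mapsto\mu_{t/2}^v$ is continuous in total variation on $H^3$. We have $\mu_t^{u_0}=\E\mu_{t/2}^{u(t/2)}$. So assertion (1) follows from (i) and dominated convergence.

Choose an open neighborhood $B$ of $0$ in $\LL$ on which $\|\mu_1^v-\mu_1^0\|_\var\le\frac12$. The function $v\mapsto\mu_1^v(B)$ is continuous, and it is positive by Lemma \ref{L6}. Fix $r>0$. By (i), there is a compact subset of $\LL$ which has $\mu_1^{u_0}$-measure at least $\frac12$ whenever $\|u_0\|_0\le r$. Hence $\mu_2^{u_0}(B)\ge\delta>0$ on this ball. For $u_0,u_0'$ in the ball, coupling the two solutions independently up to time $2$ gives
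$$\|\mu_3^{u_0}-\mu_3^{u_0'}\|_\var\le2-\delta^2.$$
Together with (iii), Lemma \ref{HARRIS} now gives the unique invariant probability measure $\mu$ and assertion (3).

The measure $\mu$ has full support by Lemma \ref{L6}. Finally, let $B'$ be a Borel set. The function $v\mapsto\mu_{t/2}^v(B')$ is continuous. Its integrals against $\mu_{t/2}^{u_0}$ and $\mu$ are $\mu_t^{u_0}(B')$ and $\mu(B')$. Both measures have full support, so each integral vanishes exactly when the function vanishes identically. This proves assertion (2).
\end{proof}

\end{document}
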